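\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{bigtheo}{Theorem}
\renewcommand{\thebigtheo}{\Alph{bigtheo}}
\newtheorem{lem}{Lemma}[section]
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\fp}{\operatorname{f.p.}}
\newcommand{\e}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\bf The bifurcation diagram of the period function\\ of reversible quadratic centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the bifurcation diagram of the period function of Loud's family
\[
L_a=(-v+uv)\partial_u+(u+Du^2+Fv^2)\partial_v,\qquad a=(D,F)\in\mathbb R^2 .
\]
We prove (Theorem~\ref{A}) that degenerate critical periods occur exactly along three analytic arcs, and we give (Theorem~\ref{B}) the number and character of the critical periods in every region of the diagram. This settles a conjecture of Marde\v si\'c, Mar\'\i n and Villadelprat from 2006. Their diagram is correct for $F\ge1/4$ and incorrect below that line, because one of the arcs does not end where predicted.
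\end{abstract}

\section{Introduction and main results}

The periodic orbits around a center of a planar vector field fill its \emph{period annulus}. Their periods define the \emph{period function}, whose isolated critical points are the \emph{critical periods}. For a family of centers, the basic problem is to divide the parameter space into regions on which the number and the character of the critical periods are constant. The boundaries of these regions form the \emph{bifurcation set} $\mathscr B$.

For quadratic centers only the reversible ones are at issue, since the period function is monotone in the other families (see \cite{CG,Zhao,LL} and references therein). After a rescaling, and leaving out a monotone case treated in \cite{GGV}, one is left with
\[
L_a=(-v+uv)\partial_u+(u+Du^2+Fv^2)\partial_v,\qquad a=(D,F)\in\mathbb R^2.
\]
Critical periods can be created at the center, at the polycycle that forms the outer boundary of the annulus, or at an orbit in its interior.

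The first mechanism was described by Chicone and Jacobs \cite{CJ}. The first period constant is a positive multiple of
\[
\Phi=10D^2+10DF-D+4F^2-5F+1 .
\]
Let $\Gamma_C$ be the ellipse $\Phi=0$ and $\mathcal E$ its interior. On $\Gamma_C$ the second period constant vanishes at the four isochrones $(0,1)$, $(0,\frac14)$, $(-\frac12,\frac12)$, $(-\frac12,2)$ and at the three points
\[
a_1=\big(-\tfrac32,\tfrac52\big),\qquad a_2=\Big(\tfrac{-11+\sqrt{105}}{20},\tfrac{15-\sqrt{105}}{20}\Big),\qquad a_3=\Big(\tfrac{-11-\sqrt{105}}{20},\tfrac{15+\sqrt{105}}{20}\Big).
\]
We write $F_3$ for the second coordinate of $a_3$, and $D=D_-(F)$ for the left branch of $\Gamma_C$.

The second mechanism is the subject of a long series of papers, among them \cite{MMV2,MMSV,MSV,MV22}. An analytic curve $D=\mathcal G(F)$, $1<F<\frac32$, joining $(-\frac12,1)$ to $(-\frac32,\frac32)$ is introduced in \cite{MMV2}. Extend it by $\mathcal G=-\frac12$ on $[\frac12,1]$ and $\mathcal G=-F$ on $[\frac32,2]$, and put
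\[
\mathcal D=\{\tfrac12<F<2,\ \mathcal G(F)<D<0\},\qquad \Gamma_B=\partial\mathcal D .
\]
We shall use the following consequence of \cite[Theorem A]{MMV2} and \cite[Theorem A(a)]{MV22}.
\begin{itemize}
\item[(O)] Let $a_0\notin\Gamma_B\cup(\{-1\}\times[0,1])\cup(\{0\}\times[0,\frac12])$. Then no critical periodic orbit tends to the outer boundary as $a\to a_0$. Near the outer boundary the period function of $L_{a_0}$ is decreasing if $a_0\in\mathcal D$, and increasing otherwise.
\end{itemize}

The third mechanism is the appearance of a \emph{degenerate} critical period, one at which the second derivative vanishes as well. Expansions at the two boundaries give germs of curves along which this happens \cite{MMV2,MV22}, but they cannot follow these curves or exclude others. Global information is available in some monotonicity regions and on particular lines, see \cite{V07,ManV,GR}. A conjecture for the whole diagram was made in \cite{MMV2} and made more precise in \cite{MV22}. It predicts three curves of interior bifurcations, going from $a_1$, $a_2$ and $a_3$ to $(-2,2)$, $(0,0)$ and $(\mathcal G(\frac43),\frac43)$ respectively. Our first result finds all the interior bifurcations.

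\begin{bigtheo}\label{A}
The parameters $a$ for which $L_a$ has a degenerate critical period form three disjoint analytic arcs:
\begin{enumerate}[$(a)$]
\item a graph $D=\delta_1(F)$, $2<F<\frac52$, joining $(-2,2)$ to $a_1$;
\item a simple arc $\delta_2$ in $\{-\frac12<D<0,\ F<\frac14\}$, joining $a_2$ to a point $(0,F_*)$ with $0.235\le F_*<\frac14$;
\item a graph $D=\delta_3(F)$, $F_3<F<\frac43$, joining $a_3$ to $(\mathcal G(\frac43),\frac43)$.
\end{enumerate}
For these parameters the critical period is unique, and the third derivative of the period function does not vanish at it.
\end{bigtheo}

Define
\[
\mathcal W_1=\{2<F<\tfrac52,\ \delta_1<D<D_-\},\qquad \mathcal W_3=\{F_3<F<\tfrac43,\ \delta_3<D<\min(D_-,\mathcal G)\}.
\]
Let $\mathcal W_2$ be the region enclosed by $\delta_2$, the segment $\{0\}\times[F_*,\frac14]$ and the short arc of $\Gamma_C$ from $(0,\frac14)$ to $a_2$.

\begin{bigtheo}\label{B}
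The bifurcation set of the period function of $\{L_a\}$ is
\[
\mathscr B=\Gamma_C\cup\Gamma_B\cup\delta_1\cup\delta_2\cup\delta_3\cup\big(\{0\}\times[F_*,\tfrac12]\big).
\]
For $a\notin\mathscr B$ the period function, read from the center outwards,
\begin{enumerate}[$(a)$]
\item has exactly two critical points, a maximum followed by a minimum, if $a\in\mathcal W_1\cup\mathcal W_2\cup\mathcal W_3$;
\item has exactly one critical point, a minimum, if $a\in\mathcal E\setminus\mathcal D$;
\item has exactly one critical point, a maximum, if $a\in\mathcal D\setminus\mathcal E$;
\item has negative derivative if $a\in\mathcal E\cap\mathcal D$, and positive derivative in all the remaining cases.
\end{enumerate}
\end{bigtheo}

Thus the conjectured diagram is right for $F\ge\frac14$, but $\delta_2$ does not reach the origin. There are no critical periods at all for $F\le0.235$. In particular, part $(a)$ of the Conjecture in \cite[\S1]{MV22} is true and parts $(b)$, $(c)$ and $(d)$ are false. The bound of two critical periods proposed by Chicone \cite{Chi} can also be read off from the diagram.

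The proof starts from the potential form of $L_a$ used in \cite{V07} and continues the period integral to the complex domain. Several tools are classical: Schaaf's criterion \cite{Sch}, the rule of signs for totally positive kernels \cite{Kar}, Wiener--Hopf factorization, and Petrov's use of the argument principle \cite{Pet}. Schaaf's criterion is applied to a dual potential, not to the one in \cite{V07}. Near the line $F=1$ we need a different argument, which obtains the sign of the second derivative at a critical period from the nodal lines of a harmonic function.

\section{Proofs of Theorems \ref{A} and \ref{B}}

\subsection{The period integral}

We use the parameters $d=2D+1$, $m=2F-1$ and $\lambda=2F$, in which
\[
\Phi(d,m)=\tfrac52d^2+\tfrac52dm+m^2-3d-3m .
\]
Let $d_-(m)\le d_+(m)$ be its roots. For $F>0$, the coordinate $\xi=x^F$ with $x=1/(1-u)$ turns $L_a$ into a potential system. Up to a positive factor the period is
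\[
T(h)=\int_{x_-}^{x_+}\frac{d\xi}{\sqrt Y},\qquad Y=h-V(x),\qquad xV'(x)=x^{m-1}(x-1)\big((1+D)x-D\big),
\]
where $x_-<1<x_+$ are the turning points and $h>h_1:=V(1)$. We take
\[
V=Ax^{m+1}+Bx^m+Cx^{m-1},\qquad A=\frac{1+d}{2\lambda},\quad B=-\frac dm,\quad C=\frac{1-d}{2(1-m)},
\]
with a logarithm in place of one term if $m\in\{0,1\}$. Rescaling $x$, or rescaling $(V,h)$, does not affect the sign of $T'$. Put
\[
z=1/x,\qquad Z=z^\lambda,\qquad P=ZY=hZ-A-Bz-Cz^2 .
\]
Then, in terms of Hadamard's finite part,
\begin{equation}\label{dual}
T'(h)=-\tfrac14\fp\int P^{-3/2}dZ .
\end{equation}

We let $x=re^{i\theta}$ vary in the universal cover of $\mathbb C\setminus\{0\}$ and write
\[
\xi=\zeta+i\eta,\qquad \omega=\arg\xi=F\theta,\qquad \vartheta=\arg Y,\qquad w=xV'/\xi,\qquad S_k=\frac{\sin k\theta}{k},
\]
with $S_0=\theta$. Note that $d\xi=F\,dV/w$. For $d<1$,
\begin{equation}\label{cont}
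T'=-\tfrac12\Re\int Y^{-3/2}d\xi,\qquad T''=\tfrac34\Re\int Y^{-5/2}d\xi .
\end{equation}
The path runs just above the real axis, from $0$ to any point of the interval following $x_+$ on which $Y<0$. This point may be $\infty$ if $d\ge-1$.

For $|d|<1$ we can rescale so that $xV'=x^{m-1}(x-1)(x+p)$, where $p=\frac{1-d}{1+d}$. With $q=p-1$,
\begin{equation}\label{ImV}
\Im V=r^m\big(rS_\lambda+qS_m-pS_{m-1}/r\big).
\end{equation}
At points where $V$ is real, adding and subtracting $\Im(we^{\pm i\omega})$ gives
\begin{equation}\label{w}
\begin{aligned}
2\sin\omega\,\Re w&=r^{F-1}\big[\tfrac{2p}r(S_{m-1}-S_2)+q(S_1-S_m)\big],\\
2\cos\omega\,\Im w&=r^{F-1}\big[\tfrac{2p}r(S_{m-1}+S_2)-q(S_1+S_m)\big].
\end{aligned}
\end{equation}
For $d<-1$ the expression for $xV'$ and the right-hand sides of \eqref{ImV} and \eqref{w} change sign. We denote by $\Gamma$ the curve that leaves $x=1$ into $\theta>0$ and along which $V$ is real and decreasing.

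The \emph{rule of signs} \cite{Kar} is the following statement. If $\rho$ changes sign $n$ times, then $s\mapsto\int\rho(y)(y+s)^{-5/2}dy$ has at most $n$ zeros counted with multiplicity. If it has $n$, then it starts with the same sign as $\rho$.

\begin{lem}\label{schaaf}
Let $I$ be the one of the sets $(-\infty,0)$, $\{0\}$, $(0,1)$, $\{1\}$, $(1,\infty)$ that contains $d$. If $\Phi(\cdot,m)$ has no zero on $I$, then $T'$ has its sign on the whole annulus. This applies if
\begin{itemize}
\item $m\le-0.53$ or $m\ge5$;
\item $d<0$ and $m\le0$;
\item $0<d<1$ and $m\in[0,1]\cup[3,\infty)$;
\item $d>1$ and $m\notin(-\frac12,1)$;
\item $d\in\{0,1\}$ and the center is not isochronous.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{dual}, $T'$ has the sign of the derivative of the period function of the potential $G(Z)=-P$ at energy $0$. This remains true for $F\le0$ if $Z$ is defined by $dZ=z^{\lambda-1}dz$. Up to a positive constant, $G''=z^{1-2\lambda}(d+(1-d)z)$, which does not involve $h$. Direct differentiation shows that, where $G''>0$, the expression $5(G''')^2-3G''G''''$ is a positive multiple of $\Phi(d',m)$, with
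\[
d'=\frac d{d+(1-d)z}\in I .
\]
Schaaf's criterion \cite{Sch} says that the derivative of the period is positive if this expression is positive where $G''>0$, and $G'G'''<0$ where $G''=0$. It is negative if $G''>0$ and the expression is negative. Here $G''$ has at most one zero, which is simple, so the condition $G'G'''<0$ holds automatically inside the potential well. If $\Phi<0$ on $I$, then $0\le d\le1$ and $G''>0$.
\end{proof}

As a function of $(A,B,C,h)$, the period satisfies $T_{AC}=T_{BB}$ and the Euler identities of the two rescalings. Put $k=m(m^2-1)$ and $h-h_1=(d-m)(e^{k\tau}-1)/k$. In the variables $(d,\tau)$ these relations become
\begin{equation}\label{pde}
2T_{d\tau}=e_2T_{dd}+e_1T_d+e_0T,
\end{equation}
where
\[
e_2=(d^2-1)(d^2-m^2),\qquad e_1=e_2'-(d^2-m^2),\qquad 4e_0=5d^2-4d-m^2 .
\]
The case $k=0$ follows by continuity. Normalize $T=1$ on $\tau=0$, and hence on $d=m$. Integrating \eqref{pde} in $d$ twice in succession gives $T'(h_1)=\Phi/12$ and
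\begin{equation}\label{second}
T''(h_1)=\frac{d(d-m)(d+2m)(2d+m)(5d+5m-2)}{288\,(d+m)}\qquad\text{on }\Phi=0 .
\end{equation}

\begin{lem}\label{wave}
$(a)$ If $d>1$ and $-\frac12<m<1$, then $T''>0$ at every zero of $T'$.

$(b)$ If $m>1$ and $d\le-m$, then $T'>0$.
\end{lem}

\begin{proof}
Every $\tau$-derivative $G$ of $T$ solves \eqref{pde}. Along the characteristics $\dot d=-e_2/2$ we have $2\dot G_d=e_1G_d+e_0G$, and $e_0>0$ in both regions. The lines $d=1$ and $d=-m$ are characteristics, and so is the curve corresponding to the saddle loop. Hence, in case $(a)$, if $G\ge0$ on $d=1$ and $G_d>0$ on $\tau=0$, then $G_d$ cannot vanish for a first time, and $G>0$ for $d>1$. In case $(b)$, where $\tau<0$, the same holds if $G\ge0$ on $d=-m$ and $G_d<0$ on $\tau=0$.

On the two lines put $t=|k\tau|$. The transform $\widehat T(s)=s\int_0^\infty Te^{-st}dt$ is a product of two Beta integrals and tends to $1$ at infinity.

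$(b)$ Take $G=-T_\tau$, so that $G_d=-e_0/2$ at $\tau=0$. On $d=-m$, up to a factor $c_1e^{c_2s}$,
\[
\widehat T=s\,\Gamma(s)^2\,\Gamma((m-1)s)/\Gamma(\lambda s).
\]
By Binet's formula, $\log\widehat T$ is the Laplace transform of $t^{-1}\big[2\psi(t)+\psi(\frac t{m-1})-\psi(\frac t\lambda)\big]$, where $\psi=\frac12\coth\frac t2-\frac1t$ is positive and increasing. This function is positive, and exponentiating gives $G>0$.

$(a)$ Take $G=T_{\tau\tau}$. At $\tau=0$,
\[
2G_d=\tfrac12e_2e_0'+e_0\big(\tfrac12e_1+\tfrac1{12}(d-m)\Phi\big)>0,
\]
because $e_1\ge d^2-m^2$ and $\Phi\ge-3(d+m)$. On $d=1$, up to a factor $c_1e^{c_2s}$,
\[
\widehat T=\Gamma(1+bs)\Gamma(\tfrac12+cs)/\Gamma(1+(b+c)s),
\]
with $(b,c)=(1,m)$ for $m>0$ and $(b,c)=(\lambda,-m)$ for $m<0$. Hence
\[
\widehat T(s)\widehat T(-s)=1-\frac{\sin\pi(b-c)s}{2\sin\pi bs\,\cos\pi cs}.
\]
The fraction is the two-sided transform of a function $R$ of mass less than $1$. As a convolution of two positive, even and unimodal kernels, $R$ is positive, even and unimodal. By Binet's formula $\log\widehat T$ is the transform of an integrable function on $t>0$, which must therefore be the restriction of $-\sum R^{*n}/n$. So $1/\widehat T(-s)$ is the transform of a positive measure $\nu$ on $t\le0$. For $t>0$ we get $T_t=-R*\nu$ and $T_{tt}=-R'*\nu\ge0$. The case $m=0$ follows by continuity.
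\end{proof}

Now let $d<0$ and $m>0$. After rescaling we may fix $B$ and $C$ and use $(h,A)$ as coordinates. Then $d$ is an increasing function of $A$ alone. Write $P=W-A$. The function $W(z)$ has a local minimum $W_0<0$ followed by a local maximum $W_1$, and the periodic orbits correspond to $W_0<A<W_1$. Let $d_c(h)$ be the value of $d$ at the center end $A=W_1$. It increases from $-\infty$ to $0$ as $h$ increases to $+\infty$ (if $m\le1$) or to $0$ (if $m>1$).

\begin{lem}\label{arc}
Let $0<m\le3$. The zeros of $T'$ with $d<0$ form a single analytic arc $A=A(h)$, defined for $d_-<d_c(h)<0$. The arc starts at the center with $d=d_-$, and $\partial_AT'<0$ along it. In particular $A'(h)$ has the sign of $T''$.
\end{lem}

\begin{proof}
Let $\Sigma$ be a path that leaves the local minimum into $\theta>0$ and along which $W$ is real and decreasing. On the ray $\theta=\theta_0:=\min(\pi,2\pi/\lambda)$ the function $W$ is never real. So $\Sigma$ stays in $0<\theta<\theta_0$ and tends to $x=0$ with $\theta\to\theta_0$. By the argument principle, $P$ has only its two real zeros between $\Sigma$ and its conjugate. Moving the path in \eqref{cont} to $\Sigma$ and integrating by parts gives
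\[
T'=\tfrac38\int_{-\infty}^{W_0}r^{-\lambda}\sin\lambda\theta\,(A-W)^{-5/2}dW .
\]
The path $\Sigma$ does not depend on $A$. It meets the ray $\theta=\pi/\lambda$ exactly once, because $\Im W=0$ is there a linear equation in $r$. By the rule of signs, $T'$ has at most one zero in $A$, and $\partial_AT'<0$ at it. Since $T'\to+\infty$ as $A\to W_0$, this zero lies in $(W_0,W_1)$ exactly when $\Phi(d_c,m)<0$.
\end{proof}

For $|d|<1$ and $0<|m|<1$, let $\tilde V$ be obtained from $V$ by changing the sign of $B$. Up to rescaling it is the potential with parameter $-d$. Let $\tilde h_1$ be its minimum and $\tilde T$ its period function, extended by zero below $\tilde h_1$. Thus the measure $d\tilde T$ has an atom at $\tilde h_1$. Both $T$ and $\tilde T$ tend to $T_\infty=\pi/(2\sqrt A)$.

On $\theta=\pi$ we have $V=e^{i\pi\lambda}\tilde V(r)$, and by the argument principle $Y$ has only two zeros in $|\theta|\le\pi$. We move the path in \eqref{cont} to that ray and use the identity $\int(\tilde V+s)^{-3/2}d\xi=\frac2\pi\int(k+s)^{-1}d\tilde T(k)$. This gives
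\begin{equation}\label{master}
T'(h)=-\frac{\sin\pi m}\pi\int\frac{k\,d\tilde T(k)}{h^2+2hk\cos\pi m+k^2}.
\end{equation}
The same formula holds with $T$ and $\tilde T$ exchanged, and it continues them analytically below $h_1$ and $\tilde h_1$.

\begin{lem}\label{small}
If $0<m\le\frac12$ and $-m<d<0$, then $T''>0$ at every zero of $T'$.
\end{lem}

\begin{proof}
Here $\tilde h_1>0$, and $\tilde T'<0$ by Lemma~\ref{schaaf}. Let $N_k(h)$ be the denominator in \eqref{master}. Since $\cos\pi m\ge0$, the quotient $N_{\tilde h_1}/N_k$ has positive derivative for $k>\tilde h_1$. Hence $(N_{\tilde h_1}T')'>0$.
\end{proof}

\subsection{Nodal lines}

In this subsection $|d|<1$, $m>\frac12$ and $T'(h)=0$. Let $\Omega$ be the component of $\{\theta>0,\ \Im V<0\}$ adjacent to $(0,1)$. It is simply connected, $0<\vartheta<\pi$ in it, and $\Gamma\subset\partial\Omega$. We write $\infty$ for the end of $\Omega$ at which, asymptotically, $\frac\pi2\le\omega\le\pi$.

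Let $f=1$, or $f=M+\lambda V-xV'$ with a constant $M>-\lambda h$. In the second case
\begin{equation}\label{exact}
fY^{-3/2}d\xi=(M+\lambda h)Y^{-3/2}d\xi-\lambda\,d(\xi Y^{-1/2}).
\end{equation}
In both cases \eqref{cont} shows that the harmonic function
\[
H(x)=\Re\int_0^xfY^{-3/2}d\xi
\]
vanishes at $0$ and at $\infty$, and that $T''$ is a positive multiple of $\Re\int_0^\infty fY^{-5/2}d\xi$.

\begin{lem}\label{nodal}
Suppose that $\overline\Omega$ contains paths $\gamma_+$ and $\gamma_-$ from $0$ to $\infty$ on which $H>0$ and $H<0$ respectively. Then $T''>0$ if $\gamma_+$ lies to the right of $\gamma_-$, that is, on the side of smaller $\theta$. Otherwise $T''<0$.
\end{lem}

\begin{proof}
The two paths are separated by an arc of $\{H=0\}$ in $\Omega$ from $0$ to $\infty$ that has positive values of $H$ on the side of $\gamma_+$. The conjugate function $H^*$ increases along it in the first case and decreases in the second. On this arc $\Re\int fY^{-5/2}d\xi=\int\Im(-1/Y)\,dH^*$, and $\Im(-1/Y)>0$.
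\end{proof}

The paths are found with the maximum principle. In the closure of a subdomain of $\Omega$, ends included, every component of $\{H<0\}$ contains a local minimum on the boundary or accumulates at a zero of $Y$. We call these points \emph{sinks}. Only one negative component accumulates at a given zero of $Y$, because $H\sim\Re(cY^{-1/2})$ there. \emph{Sources} are defined in the same way for $\{H>0\}$. The point $x_-$ is a sink and not a source, since $H=0$ on $(0,x_-)$ and $H\to-\infty$ on its other side.

Orient a boundary arc so that the subdomain is on its right, and let $\chi$ be the argument of $fY^{-3/2}d\xi$ along it. Then $H$ increases where $\cos\chi>0$. A local minimum requires $\chi\equiv\frac\pi2$, and a local maximum requires $\chi\equiv-\frac\pi2$, modulo $2\pi$.

\begin{lem}\label{shield}
$(a)$ If $1\le m<\frac53$ and $-1<d<0$, then $T''>0$ at every zero of $T'$.

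$(b)$ If $1<m\le2$ and $0<d<1$, then $T''<0$ at every zero of $T'$.
\end{lem}

\begin{proof}
We take $f=1$.

$(a)$ Here $q>0$, and by \eqref{ImV} the rays $\theta=\pi/m$, $2\pi/\lambda$ and $2\pi/m$ lie in $\Omega$. On $\Gamma$ we have $\theta<\pi/m$, so $\Re w>0$ by \eqref{w}. Thus $H$ increases on $(x_-,1)$ and then decreases to $0$ along $\Gamma$. On the ray $\omega=\pi$ we have $\chi=\pi-\frac32\vartheta\in(-\frac\pi2,\pi)$. So this ray carries no source of $\Omega\cap\{\omega<\pi\}$, and $H>0$ on it near $0$. Its initial part is therefore joined to $\Gamma$ within $\{H>0\}$, which gives $\gamma_+$.

On the line $\Re x=-\lambda q/(2m)$, $\frac\pi2<\theta<\frac{3\pi}2$, one has $\arg(-V)=(m-1)\theta$ if $m>1$, and $\Im V=-p\theta$ if $m=1$. So this line lies in $\Omega$, and $\vartheta>(m-1)\theta$ on it, because $h<0$ when $m>1$. Along it, traversed upwards, $\chi=\frac\pi2+\frac{m-1}2\theta-\frac32\vartheta\in(-\pi,\frac\pi2)$. Hence it carries no sink, and $H$ increases to $0$ near its top.

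Let $\mathcal O$ be the part of $\Omega\cap\{\omega<2\pi\}$ to the right of this line. On the ray $\omega=2\pi$ we have $\chi=2\pi-\frac32\vartheta\in(\frac\pi2,2\pi)$. So the ray carries no sink, and $H<0$ on it near $0$. If $m=1$, the whole ray lies in $\Omega$ and leads to the same end as the bottom of the line. That end is then the only possible sink besides $x_-$.

If $m>1$, the ray leaves $\Omega$ at one point. From this corner $\partial\mathcal O$ follows a curve of increasing $V$, in $2\pi/m<\theta<4\pi/\lambda$, to that end. In this sector
\[
S_1+S_m\le2\sin\omega\cos\tfrac{(m-1)\theta}2<0\qquad\text{and}\qquad S_{m-1}+S_2>0 .
\]
For the second inequality use $S_{m-1}>\frac12$ if $m\le\frac32$, and $S_{m-1}+S_2\ge\sin\omega\cos\frac{(3-m)\theta}2>0$ otherwise. So $\Im w>0$ by \eqref{w}. Consequently $\chi\equiv-\arg w-\frac32\vartheta$ is never $\frac\pi2$, and $H$ increases where $\vartheta=\pi$. The only sink besides $x_-$ is the zero of $Y$ on this curve if there is one, and the corner otherwise.

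The path $\gamma_+$ separates $x_-$ from the negative components that contain the start of the ray and the top of the line. These components therefore have the same sink and coincide, which gives $\gamma_-$.

$(b)$ Now $q<0$. On the ray $\omega=\frac\pi2$ the three terms of $-V$ have arguments in $[0,\frac{2\pi}3]$, so $\vartheta$ passes through $\frac{2\pi}3$ exactly once. Thus $H$ first decreases and then increases, and this ray is $\gamma_-$.

Consider $\Omega\cap\{\frac\pi2<\omega<\pi\}$. Its other side follows the ray $\omega=\pi$, which starts with $H>0$ and carries no source, and then a curve of increasing $V$ in $\pi/m<\theta<2\pi/\lambda$. On this curve $S_1+S_m>0$ and $S_{m-1}>\frac12$, so $\Im w<0$. Hence $\chi\not\equiv-\frac\pi2$, and $H$ decreases to $0$ along the final part, where $\vartheta=\pi$. The only source is the starting point of that part, which gives $\gamma_+$.
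\end{proof}

For $m<1$ the choice $f=1$ fails, because $H$ becomes negative far out on $\Gamma$. The second choice of $f$ repairs this.

\begin{lem}\label{hard}
If $\frac12<m<1$ and $d_-\le d<0$, then $T''>0$ at every zero of $T'$.
\end{lem}

\begin{proof}
Put $\e=1-m$, $\alpha=\pi\e$, $\beta=\e\theta/2$ and
\[
b=\frac{\lambda q}{2m},\qquad\kappa=b-q=\frac{\e b}\lambda,\qquad\Delta=\frac{\lambda(1-\kappa)(1+b)}\e,\qquad M=\frac9{\e^3}.
\]
Then
\[
\lambda V=x^{-\e}\big((x+b)^2+\Delta\big),\qquad f=M+Bx^m+2Cx^{-\e}=M+\tfrac2\lambda x^{-\e}\big(b(x+b)+\Delta\big).
\]
Since $(m+4)^2\,\Phi(-\frac{4m}{m+4},m)=m^2(1-m)(4-m)>0$, we have $d>-\frac{4m}{m+4}$. This gives
\[
\kappa\le\frac{4\e}{1+3\e},\qquad\e b\le1.2,\qquad0<\e^2\Delta=1-(m-\e b)^2\le1 .
\]
The ray $\theta=\pi$ lies in $\Omega$. In $0<\theta<2\pi$ the real locus of $V$ consists of $\Gamma$ and of one curve $\Gamma'$ in $\theta>\pi$. Along $\Gamma'$ the function $V$ increases from $-\infty$ to $+\infty$, and $\Gamma'$ ends at $\infty$. We write
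\[
x+b=\pm e^{i\beta}(y+iN),\qquad n=\e N,
\]
with the minus sign for $\theta>\pi$. On both curves $y,N>0$ and $2yN=\Delta\sin2\beta$.

\smallskip
\emph{Step 1: the path $\gamma_+$.} Follow the path $\Sigma$ of Lemma~\ref{arc} from $0$ to the ray $\theta=\pi/\lambda$, where it meets $\Gamma$, and then follow $\Gamma$.

On $\Sigma$ the function $\xi Y^{-1/2}$ is imaginary, so $dH$ is a negative multiple of $d\Im Z$. Since $\Im Z$ goes from $+\infty$ to $0$, it suffices to show that $P_Z=h-(f-M)/\lambda$ is never real there. If it were, then $qrS_m=2pS_\e$, so $r>1$, and the equation of $\Sigma$ would read
\[
hr^\e\sin\lambda\theta=2C\sin^2\theta\cot m\theta .
\]
This forces $m\theta>\frac\pi2$, whence $|\sin\lambda\theta|\ge2\sin\theta|\cos m\theta|$ and $hr^\e\le C$. That contradicts $h>h_1>C$.

On the remaining part of $\Gamma$ we have $\zeta<0$. By \eqref{exact} and an integration by parts,
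\[
H=(M+\lambda V)\zeta Y^{-3/2}-\tfrac32(M+\lambda h)\int_Y^\infty\zeta Y^{-5/2}dY,
\]
which is positive once $M+\lambda V\le0$. We show that $H$ decreases before that, i.e.\ that
\[
\Re(f/w)=(M+\lambda V)\Re(1/w)-\zeta>0 .
\]
Only points with $\Re w<0$ need attention. From $r^{\e/2}w=y+iN-\kappa e^{-i\beta}-\frac pre^{-i(\theta+\beta)}$ we get $\Im w\ge r^{-\e/2}N$ at such points, and
\[
\frac\zeta{\Re w}=\frac{\lambda/\e-E_1}{1-E_1-E_2},\qquad E_1=\frac{\Delta\sin\beta}{\kappa N},\qquad E_2=-\frac{p\cos(\theta+\beta)}{\kappa r\cos\beta}.
\]
For $\pi/\lambda\le\theta\le\pi$ one has $\sin\beta\ge\frac{3\e}{2\lambda}$ and $-\cos(\theta+\beta)/\cos\beta\ge\frac{3\e}\lambda$. Also $r\le N+b$. The bound on $\kappa$ then gives
\[
E_1\ge\frac{c_1}n,\qquad E_2\ge\frac{c_2}{n+1.2},\qquad c_1=\frac{3.18\,m}{1+3\e},\qquad c_2=3.25\,\e ,
\]
where $c_1\ge0.63$ and $c_1+c_2\ge2.14$. As $E_1+E_2<1$, it follows that $n>1.4$. Since $y<\kappa$, this implies $V<0$.

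Furthermore $\lambda-\e c_1/n\ge1.5-0.32/n$ and $r^{-\e}\ge(2n+2.4)^{-1/2}$, and the quotient $\zeta/\Re w$ increases with $E_1$. The required inequality $M<|w|^2\zeta/\Re w$ therefore follows from
\[
\frac{1.5n^2-0.32n}{\sqrt{2n+2.4}}-9\Big(1-\frac{0.63}n-\frac{1.51}{n+1.2}\Big)>0 .
\]
The left side is convex. Its minimum, attained near $n=2.34$, exceeds $0.06$.

\smallskip
\emph{Step 2: an outer boundary.} Put $\phi=\frac\pi4+\frac\alpha2$. Follow the ray $\theta=2\pi$ up to $r=1$, then the half-line $\Lambda$ given by $x=1-se^{i\phi}$ until it meets $\Gamma'$, and then $\Gamma'$. Let $\mathcal O$ be the region between this path and $\gamma_+$. We claim that the only possible sink of $\mathcal O$ is the zero of $Y$ on $\Gamma'$, and that $H<0$ near both ends of the path. This yields $\gamma_-$, and Lemma~\ref{nodal} then finishes the proof.

On the ray, $-2\alpha<\arg f<0$ and $0<\vartheta<\pi-2\alpha$. Hence $\chi\in(\frac\pi2,2\pi)$, and $\chi\to\frac\pi2$ at $0$.

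Next we show that $n\le2.2$ on the last two pieces. They satisfy $yN\le\Delta/2$ and
\[
N\cos(\phi-\beta)-y\sin(\phi-\beta)\le(1+b)\sin\phi,
\]
with equality on $\Lambda$. Let $\phi_0=\frac\pi4-\frac{\e\phi}2$, and note that $\sin\phi<1.16\cos\phi_0$ for $0<\e<\frac12$. If $\theta\ge\pi+\phi$, then $0<\phi-\beta\le\phi_0$. If $\theta\le\pi+\phi$, then $\omega-\pi\le\phi_0$, so $N-b\sin\beta\le(y+b\cos\beta)\tan\phi_0$. In both cases $N\le1.16(1+b)+\max(y,0)$. Hence $n\le1.972+\frac1{2n}$, and $n\le2.2$.

On $\Lambda$ we have $\arg(dY/ds)=2\phi-\pi-2\beta+\arg(1+p/x)\in[-\frac\pi2-\alpha,\frac\pi2-\alpha]$. Thus $\Re(e^{i\alpha}Y)$, which is positive at $s=0$, stays positive, and $\vartheta<\frac\pi2-\alpha$. Also $r>0.7$ and $-(1+b)\le y\le\Delta/(\sqrt2(1+b))$. So $|x+b|\le2.8/\e$ and $|f-M|\le7/\e^2<\e M$, which gives $|\arg f|<\alpha$. Therefore
\[
\chi=\pi+\phi-\beta-\tfrac32\vartheta+\arg f\in(\tfrac\pi2,2\pi).
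\]
The corner $r=1$ is not a minimum, because $\chi$ jumps downwards there within $(\frac\pi2,2\pi)$.

\smallskip
\emph{Step 3: the piece of $\Gamma'$.} Since $b<p$, on $\Gamma'$ we have
\[
\arg(x-1)-\beta\le\arg w\le\tfrac{3\pi}2-\arctan(y/N)-|\arg(1-1/x)| .
\]
In particular $\Im Y$ decreases along $\Lambda$ at any point of $\Gamma'$, so there is only one crossing. We prove that
\begin{equation}\label{angle}
0<\arg w-\arg f<\tfrac{3\pi}2 .
\end{equation}
Then $\chi\equiv\arg f-\arg w-\frac32\vartheta$ is never $\frac\pi2$. At the corner with $\Lambda$ the difference in \eqref{angle} exceeds $\frac\pi2$, so $H$ decreases there. At $\infty$ it tends to $\alpha/\lambda$, so $H$ increases to $0$. Thus \eqref{angle} gives the claim of Step 2.

Note that $r>1$ on $\Gamma'$ by \eqref{ImV}, since $S_\lambda,S_m<S_\e$ for $0<\theta<2\pi$. Moreover, on $\Gamma'$,
\[
r^\e\Im f=qrS_m-2pS_\e=-r^2S_\lambda-pS_\e .
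\]
If $\Im f>0$, then $S_m>0>S_\lambda$, so $\omega<\pi$. Hence $\Im(e^{i\beta}f)=(M-2Cr^{-\e})\sin\beta+Br^m\sin\omega>0$. This gives $0<\arg f<\pi-\beta$ and proves \eqref{angle}.

Let $\Im f\le0$. Then $|\Im f|\le\frac2\lambda r^{-\e}(2yN+bN\cos\beta)$, and it suffices to show that
\begin{equation}\label{need}
|\Im f|<\Big(\frac yN+\frac{N\cos\beta}{r(r+1)}\Big)\Re f,
\end{equation}
because the second term in the bracket is at most $\tan|\arg(1-1/x)|$.

Suppose first that $N\le\sqrt\Delta$. The condition $\Im f\le0$ implies $M-\Re f\le\frac2\lambda(\Delta+bN/\sin\beta)$. Using $\sin\beta\ge\sqrt2\,\e$ we obtain
\[
M-\Re f+\frac Ny|\Im f|\le\frac2\lambda\Big(3\Delta+\frac{2b\sqrt\Delta}{\sin\beta}\Big)\le\frac{4.3}{\e^3}<M,
\]
which gives \eqref{need}.

If $N\ge\sqrt\Delta$, then $\e y\le\frac12$. Hence $\e r\le2.8$ and $|f-M|<2.5/\e^3$, so $\Re f>6.5/\e^3$. Now \eqref{need} follows term by term from
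\[
\frac{4N^2}\lambda<\frac{6.5}{\e^3}\qquad\text{and}\qquad\frac{2b}\lambda r^m(r+1)\le\frac8{1+3\e}\Big(\frac{2.8}\e\Big)^{1-\e}\frac{2.8+\e}\e<\frac{6.3}{\e^3}.
\]
In both inequalities the worst case is $\e=\frac12$.
\end{proof}

\subsection{Stieltjes representations}

Let $-m<d<-1$ and $x_2=-p$. Then $x_2>\frac{m+1}{m-1}$ is the saddle, and $V$ has two roots $x_a<x_2<x_b$. On the arc $r=x_2$, $0<\theta\le\pi/\lambda$,
\[
r^{-m}\Im V=x_2(S_m-S_\lambda)-(S_{m-1}-S_m)\ge\frac{2\sin m\theta\,(1-\cos\theta)}{m-1}>0 .
\]
So the curve $\Gamma_2$ that leaves $x_2$ with $V$ real and increasing lies in $r>x_2$, $0<\omega<\frac\pi2$. For $d=-1$ we take $x_b=\infty$ and $\Gamma_2$ empty.

\begin{lem}\label{stieltjes}
$(a)$ If $m>2$ and $0<|d|<1$, then $T'$ has at most one zero, counted with multiplicity.

$(b)$ Let $\frac32<m<5$ and $-m<d\le-1$. Then $T'$ has at most two zeros in $h<0$, counted with multiplicity, and $T'''>0$ at a double zero. There is at most one if $\frac53\le m\le3$ or $d=-1$.

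$(c)$ In the range of $(b)$, let $h\to0^-$. If $m<\frac53$, then $T''\to+\infty$, uniformly in $d$ and locally uniformly in $m$. If $m=3$, then $T'\to-\infty$, locally uniformly in $d$.
\end{lem}

\begin{proof}
Let $\Gamma_0$ be the curve that leaves $x=0$ in the direction $\theta=\pi/(m-1)$, with $V$ increasing from $0$. In case $(a)$, by \eqref{ImV}, it is confined to $\pi/m<\theta<2\pi/m$ and goes to infinity with $\omega\to\pi$. In case $(b)$ it is the level set $\arg(-V)=\pi$ in $0<\theta<2\pi$, where $V$ has neither zeros nor critical points. It goes to infinity with $\omega\to\frac{3\pi}2$, or with $\omega\to\pi+\frac\pi m$ if $d=-1$. In both cases the only points between $\Gamma_0$ and the real axis at which $V<0$ are those of $\Gamma$, where $Y>0$. So \eqref{cont} gives
\[
T'(h)=\tfrac34\int_0^\infty(\eta_0+\eta_2)(V-h)^{-5/2}dV,
\]
where $\eta_j$ is the value of $\eta$ on $\Gamma_j$. We set $\eta_2=0$ for $V<V(x_2)$, and identically if $d\ge-1$.

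On a ray $\omega=j\pi$ the equation $\Im V=0$ is linear in $r$, so $\Gamma_0$ crosses each such ray at most once. This proves $(a)$. In case $(b)$ it shows that $\eta_0$ is negative throughout if $\frac53\le m\le3$, and otherwise is first positive and then negative.

It remains to show that $\eta_2^2-\eta_0^2$ increases where $\eta_0<0<\eta_2$. The signs of $\eta_0+\eta_2$ then form a subsequence of $(+,-,+)$, and the rule of signs gives $(b)$. We use $d\eta^2/dV=\lambda\eta\Im(1/w)$ and $-w=\xi(1-1/x)(1-x_2/x)$.

On the part of $\Gamma_0$ with $\pi<\omega<2\pi$, this derivative is at most $\lambda$, because $|w/\xi|\ge|\sin\omega|$. The last inequality is clear if $\cos\theta\le0$. Otherwise use $|w/\xi|\ge\sin^2\theta$. If $\theta<\frac\pi2$, then $|\sin\omega|\le|\sin3\theta|\le\sin^2\theta$. If $\theta>\frac{3\pi}2$, then $\theta<\frac{8\pi}5$ and $\omega>\frac{15\pi}8$, so again $|\sin\omega|<\sin^2\theta$.

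On $\Gamma_2$ write $-w=x^{F-1}\varphi$, with $\varphi=x-1-x_2+x_2/x$. Then $0<\Im\varphi<r\sin\theta$, and the equation of the curve gives
\[
2mS_m\Re\varphi=(S_{m-1}-S_\lambda)\big((m-1)r-\lambda x_2/r\big)>0 .
\]
Also $\Re w>0$ by \eqref{w}, since $S_2-S_{m-1}<S_1-S_m$. Thus $\nu=\arg(-w)$ lies in $[\frac\pi2,\frac\pi2+\gamma]$, where $\gamma=\omega-\theta$. Consequently
\[
\eta\Im\frac1w>\frac{\sin\omega\,\sin\nu\,\sin(\nu-\gamma)}{\sin\theta}\ge\frac{\sin\omega\cos\gamma}{\sin\theta}\ge1,
\]
and the derivative exceeds $\lambda$. This proves $(b)$.

For $\frac32<m<\frac53$ we have $\eta_0\sim cV^{F/(m-1)}$ at $V=0$, with $c>0$ and exponent less than $\frac52$, uniformly for $-m\le d\le-1$. For $m=3$ we have $\eta_0\sim-cV^{3/2}$. This gives $(c)$.
\end{proof}

\begin{lem}\label{mellin}
If $1<m\le\frac32$ and $-m<d\le-1$, then $T'''>0$ at every multiple zero of $T'$.
\end{lem}

\begin{proof}
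Put $t=\log(h_1/h)$, $g=dT/dt$, $c=\frac1{m-1}\ge2$ and $\mathcal L=(\partial_t+c)(\partial_t+\frac c2)$. We show that $\mathcal Lg>0$ for $t>0$.

For $-\frac12<\Re s<-\frac1{2m}$, let $I_1$, $I_2$, $I_3$ be the integrals of $|V|^{s-1/2}d\xi$ over $(0,x_a)$, $(x_a,x_b)$ and $(x_b,\infty)$. Let $J_1$, $J_2$ be the integrals of $|V|^{s-1/2}d\eta$ over $\Gamma$ and $\Gamma_2$. Moving these curves to the real axis gives $J_1=\cos\pi s\,I_2+\sin2\pi s\,I_3$ and $J_2=\cos\pi s\,I_3$. Comparing the rays $\theta=0^+$ and $\theta=2\pi^-$ gives $\sin\frac{\pi s}c\,I_1=\cos\pi ms\,I_2+\sin\pi\lambda s\,I_3$. Hence
\[
\cos\pi s\,I_1=\frac{\cos\pi ms}{\sin(\pi s/c)}J_1+J_2 .
\]
For $t<0$ put $T_*=2\int_{\Gamma\cap\{V>h\}}(V-h)^{-1/2}d\eta$. The Laplace transforms of $T$ on $t>0$ and of $T_*$ on $t<0$ are $|h_1|^{-s}\mathrm B(s,\frac12)I_1$ and $2|h_1|^{-s}\mathrm B(\frac12-s,\frac12)J_1$. So, for $t>0$,
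\[
g=k*T_*+\tfrac34\int_{\Gamma_2}\frac{|h|\,\eta\,dV}{(V-h)^{5/2}},\qquad\text{where }k\text{ has transform }\frac s2\Big(1+\cot\pi s\cot\frac{\pi s}c\Big).
\]
The kernel $|h|(V-h)^{-5/2}$ is positive, and so are its images under $\partial_t+1$ and $(\partial_t+2)(\partial_t+1)$. Hence so is its image under $\mathcal L$.

On $\Gamma$ we can write $-\arg(x_{a,b}-x)=\gamma\pm\sigma$, with $\gamma=\omega-\theta$. Then $\Im w$ is a positive multiple of $(m-1)\sin\omega+2\cos\gamma\sin^2\sigma/\sin\theta>0$. So $\eta$ increases along $\Gamma$, and $T_*>0$. It remains to prove that $\mathcal Lk>0$ for $t>0$.

The function $\mathcal Lk$ is a negative multiple of the convolution of the strictly log-concave function $e^{ct}(1+e^{ct})^{-3}$ with $\Re[(\frac c2-1)\varpi+\varpi^2]$, where $\varpi=(1-e^{t-i\pi/c})^{-1}$. The angle $\psi=-\arg\varpi$ increases from $0$ to $\pi-\frac\pi c$, and $|\varpi|=\cos\psi+\cot\frac\pi c\sin\psi$. The real part has the sign of $(\frac c2-1)\cos\psi+|\varpi|\cos2\psi$. It is positive for $\psi<\frac\pi4$. It changes sign once in $[\frac\pi4,\frac\pi2)$, where $|\varpi\cos2\psi|/\cos\psi$ increases. It is negative afterwards, because $|\varpi|\le(\cot\frac\pi c-1)|\cos\psi|$ for $\psi\ge\frac{3\pi}4$. Thus $\mathcal Lk$ changes sign at most once, from negative to positive.

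Finally, inverting the transform along the imaginary axis, with half a residue at $s=0$, gives
\[
\mathcal Lk(0)=\frac{3c^3}{16\pi^4}\Big(N(c)-\frac{2\pi^2}3\Big),\qquad N(c)=\sum_{(i,j)\in\mathbb Z^2\setminus\{0\}}\frac c{(|i|c+|j|)^3}.
\]
We have $N(2)=2\pi^2/3$. Separating the terms with $i=0$ gives $N'(c)\ge6\sum_{j\ge1}j^{-3}-2\pi^2/3>0$ for $c\ge2$. So $\mathcal Lk(0)\ge0$, and the lemma follows.
\end{proof}

\subsection{The strip $0<d<1$, $m<0$}

Put $\mu=-m\le0.54$, so that $\lambda=1-\mu$. By Lemma~\ref{schaaf}, $d\tilde T$ is a positive measure. If $d\le\mu$, then $\tilde h_1\ge0$ and \eqref{master} gives $T'>0$.

Let $d>\mu$, so that $\tilde h_1<0$, and normalize $T_\infty=1$. Set $t_1=\log h_1$, $t_2=\log|\tilde h_1|$ and
\[
T_+=T(e^t)1_{t>t_1},\qquad T_-=T(e^t)1_{t<t_1},\qquad\Theta=\tilde T(-e^t)1_{t>t_2},
\]
\[
g=e^tT'(e^t),\qquad\tilde g_\pm=e^t\tilde T'(\pm e^t).
\]
The kernel $K_b(t)=\frac{\sin\pi b}{2\pi(\cosh t+\cos\pi b)}$ has transform $\sin\pi bs/\sin\pi s$. With derivatives in the sense of distributions, formula \eqref{master} and its companion read
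\[
g=K_\mu*\tilde g_+-K_\lambda*(\tilde g_-+\Theta'),\qquad\tilde g_+=K_\mu*T_+',\qquad\tilde g_-=K_\lambda*T_+' .
\]
The measures $\tilde g_+$ and $\tilde g_-+\Theta'$ are positive, with masses $\mu$ and $\lambda$. Hence
\[
1-\mu^2\le T(h)\le1+\lambda^2\qquad\text{for all }h>0 .
\]

Also $\Theta>0$ for $t>t_2$. Indeed, for $k<\tilde h_1$ we have $\tilde T(k)=\pm2\Re\int(k-\tilde V)^{-1/2}d\xi$, taken along the segment from $0$ to the turning point in $0<\theta<\pi$. On this segment $\Im\tilde V<0$ by \eqref{ImV}, and $\omega<\frac\pi2$. So the integrand has positive real part, and $\tilde T$ never vanishes.

Taking transforms and using $g=T_+'+T_-'$, we obtain $g=J*\nu$, where $J(t)=\frac1{4\pi\mu}\sech\frac t{2\mu}$ and
\begin{equation}\label{nu}
\nu=-L'*T_--\Theta'=(K_{3\mu-1}-K_\lambda)'*T_++K_{2\mu-1}'*\Theta-\Theta',
\end{equation}
with $L(t)=\lambda^{-1}K_{(2\mu-1)/\lambda}(t/\lambda)$. Away from $t_2$ we have $\nu(t)=2\Re g(t+i\pi\mu)$.

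\begin{lem}\label{petrov}
If $\mu<\frac12$, then $T'$ has at most one zero in $h>0$, counted with multiplicity.
\end{lem}

\begin{proof}
The kernels $L$, $K_{2\mu-1}$ and $K_{3\mu-1}-K_\lambda$ are negative and increase with $|t|$. Hence $\nu<0$ for $t<t_2$. For $t\ge t_1$ this follows from the first expression in \eqref{nu}, and for $t\le t_1$ from the second.

We apply the argument principle to $\Psi=h^2T'$ in a large sector $|\arg h|<\pi\mu$, following the upper half of its boundary. By \eqref{master}, $\Im\Psi>0$ when $\Im h>0$ and $|\tilde h_1|\Re(1/h)<\cos\pi\mu$. This covers the large arc and the ray down to the pole $|\tilde h_1|e^{i\pi\mu}$, which is reached with $\arg\Psi=\frac\pi2+\pi\mu$. Going around the pole adds $\pi$. On the rest of the ray $\Re g<0$, so $\arg\Psi<\frac{3\pi}2+\pi\mu$. The small arc at the origin, where $T'$ is analytic, subtracts at least $2\pi\mu$. The total increase is a multiple of $\pi$ smaller than $\frac{3\pi}2$, so the sector contains at most one zero.
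\end{proof}

\begin{lem}\label{convex}
Let $\frac12\le\mu\le0.54$ and $R=g\cosh\frac{t-t_2}{2\mu}$. If $t_1-t_2\ge3$, then $R>0$ for $t\ge t_1$. Otherwise, for $t\ge t_1$, the function $R$ has positive second derivative with respect to $\tanh\frac{t-t_2}{2\mu}$. For $\mu=\frac12$ its first derivative is positive.
\end{lem}

\begin{proof}
Put $\sigma=2\mu-1$. The quotient of the transforms of $\tilde g_-$ and $\tilde g_+$ is $\sin\pi\lambda s/\sin\pi\mu s$, so $\tilde g_->0$. Thus $-\Theta'$ consists of a negative atom at $t_2$ and a positive density on $t>t_2$, each of mass at most $\lambda$. It follows that $-(J*\Theta')/J(t-t_2)$ has positive derivative. This proves the last assertion, since $L=0$ for $\mu=\frac12$. Note also that $\max(0.708,1.5\lambda)\le T\le1.25$.

Let $t_1-t_2\ge3$. For $t\ge t_1$ we have $g\ge-J*\Theta'$, because $J*L$ is even and unimodal. For $j\ge0$ we have $\tilde g_-(t_1-j)\ge1.5\lambda K_\lambda(j)\ge0.21\lambda\sech j$. So
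\[
-4\pi\mu\,(J*\Theta')(t_1)\ge\lambda\big(0.21\tanh3-\sech\tfrac3{1.08}\big)>0,
\]
and the first assertion follows.

Let $t_1-t_2<3$ and $t\ne t_2$. We bound $\nu$ from below using \eqref{nu}.
\begin{itemize}
\item For $t>t_1$ we have $\nu\ge0.708\,L(t-t_1)\ge0.708\,\sigma\sech^3\frac{t-t_1}{2\mu}$. Here we used $\cosh cj\le(\cosh j)^{c^2}$ with $c=\mu/\lambda$.
\item For $t_2<t<t_1$ we have $\nu=K_{3\mu-1}'*T_++K_\sigma*\Theta'\ge1.5\lambda K_{3\mu-1}(3)-\lambda K_\sigma(0)>0$.
\item For $t<\min(t_1,t_2)$ we have $\nu\ge1.25\min(K_{3\mu-1}-K_\lambda)\ge-0.0054\,\sigma$. Indeed, with $c=|\cos\pi\mu|$,
\[
K_{3\mu-1}-K_\lambda=\frac{2c\sin\pi\mu}\pi\cdot\frac{1-2c^2-c\cosh t}{(\cosh t+c)(\cosh t-3c+4c^3)},
\]
which as a function of $|t|$ decreases to a minimum not below $-0.0043\,\sigma$ and then increases.
\end{itemize}
Now measure $t$ from $t_2$ in units of $2\mu$. The second derivative in question is a positive multiple of $\int\sinh^2k\,\sech^3(t-k)\,\nu(k)\,dk$. Replace $\nu$ by the lower bounds above, which change sign at $t_1$. Since $\cosh(t_1-k)/\cosh(t-k)$ increases with $k$, it suffices to treat $t=t_1$. With $y=\tanh|k-t_1|$ and $b=\tanh t_1$, the resulting integral is at least $\sigma\cosh^2t_1$ times
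\[
0.708\int_0^1(1-y^2)(y+b)^2dy-0.0054\int_0^1\frac{(y-b)^2}{\sqrt{1-y^2}}\,dy\ge0.708\cdot\tfrac{19}{480}-0.0054\cdot4.36>0 .
\]
For $\sigma=0$ the strict inequality comes from $\tilde g_->0$.
\end{proof}

\subsection{Transversality and conclusion}

We shall need the limit $d\to1$ in the last strip. With $B=C=1$ this means $A\to0$. By \eqref{dual}, $hT'=-\frac14\fp\int P^{-3/2}d(z+z^2)$. This integral can be computed on the ray $\theta=\pi$, where $|P|\ge h|Z|\sin\pi\lambda$. So $T'$ and its derivatives in $(h,\mu)$ extend continuously to $A=0$, $h>0$, and \eqref{dual} remains valid there.

\begin{lem}\label{trans}
Suppose that $T'=T''=\partial_dT'=0$ at some $h>h_1$.

$(a)$ This cannot happen if $3<m<5$ and $d<-1$.

$(b)$ If $\frac12<\mu\le0.54$ and $0<d<1$, then $\partial_\mu T'>0$. The same inequality holds at every multiple zero of $T'$ for $A=0$.
\end{lem}

\begin{proof}
Let $\ell(\varphi)=\fp\int\varphi P^{-5/2}dZ$. Because of the two rescalings, all the first derivatives of $T'$ in $(h,A,B,C)$ vanish. So $\ell$ annihilates $1$, $z^\lambda$, $z$ and $z^2$. These functions span the kernel of the disconjugate operator
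\[
\mathcal N=\prod_{j\in\{0,\lambda,1,2\}}(z\partial_z-j).
\]
If $\mathcal N\varphi>0$, then subtracting the Hermite interpolant at the two turning points leaves a positive function with double zeros, on which $\ell$ is an ordinary integral. Hence $\ell(\varphi)=\int\mathcal N\varphi\,d\Pi$ for a measure $\Pi$ with positive density. The functional $\ell$ also annihilates the functions
\[
\varphi_j=z^j\big((\lambda+j)P-\tfrac32zP_z\big),
\]
which give exact forms.

$(a)$ Here $A,C<0<B$. From $\varphi_{-\lambda}$ and $\varphi_{2\lambda}$ we get
\[
\int z^{1-\lambda}(z-z_1)\,d\Pi=0,\qquad\int z^{1+2\lambda}(z-z_2)\,d\Pi<0,
\]
where
\[
z_1=\frac{(2\lambda-1)(\lambda+1)B}{4m(\lambda-2)|C|},\qquad z_2=\frac{(2\lambda-1)^2B}{4m(\lambda+2)|C|}.
\]
The first relation implies $\int z^{1+2\lambda}(z-z_1)\,d\Pi>0$. Since $z_2<z_1$ for $\lambda<8$, this contradicts the second.

$(b)$ Take $B=C=1$. By \eqref{dual}, $\partial_\mu T'=-\frac3{8\lambda}\ell\big((z+2z^2)\log z\big)$. This is a positive multiple of $\int z(z_3-z)\,d\Pi$, where $z_3=\frac\mu{4(1+\mu)}>\frac1{12}$. The term of $\mathcal N\varphi_\lambda$ containing $h$ is positive, so
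\[
\int z^{1+\lambda}(z_4-z)\,d\Pi>0,\qquad z_4=\frac{(3-4\lambda)\mu}{4(3-2\lambda)(2+\lambda)}<\frac1{12}.
\]
As $z(z_3-z)\ge z_3^{-\lambda}z^{1+\lambda}(z_3-z)$, the claim follows.

For $A=0$ the functional annihilates $z$ and $z^2$, and it converges at $z=0$ on all the functions involved. We use $\mathcal N=(z\partial_z-1)(z\partial_z-2)$ and interpolate only at the positive turning point. The same argument applies, now with $z_3=\frac12$ and $z_4=\frac{(3-4\lambda)\mu}{2(3-2\lambda)(1+\lambda)}<\frac12$.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{A} and \ref{B}]
By Lemmas \ref{schaaf}, \ref{wave}$(a)$, \ref{shield}$(b)$, \ref{stieltjes}$(a)$, \ref{petrov} and \ref{convex}, the derivative $T'$ of a non-isochronous center has at most one zero, which is simple, outside the three sets
\[
\{d<0,\ 0<m\le3\},\qquad\{d<0,\ 3<m<5\},\qquad\{0<d<1,\ \tfrac12<\mu<0.53\}.
\]
Outside these sets, the sign of $\Phi$ and statement (O) therefore give Theorem~\ref{B}. On $d=1$ there is no critical period. We now treat the three sets in turn.

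\smallskip
\emph{The set $d<0$, $0<m\le3$.} Consider the arc of Lemma~\ref{arc}, and put $m_3=2F_3-1\approx1.525$. By \eqref{second}, its initial slope is positive for $m<m_3$ and negative for $m>m_3$.

If $m\le1$, a first critical point of $A(h)$ would satisfy $-m<d_-<d<0$. This is excluded by Lemmas \ref{small}, \ref{shield}$(a)$ and \ref{hard}, so $A(h)$ increases. For $m>1$ the arc stays in $d>-m$, by Lemma~\ref{wave}$(b)$.

If $1<m<\frac53$, then Lemmas \ref{shield}$(a)$, \ref{stieltjes}$(b)$ and \ref{mellin} show that every critical point of $A(h)$ is a nondegenerate minimum. So there is at most one, and there is none for $m\le m_3$. For $m_3<m<\frac53$ the slope is positive near $h=0$, by Lemmas \ref{shield}$(a)$ and \ref{stieltjes}$(c)$, so there is exactly one. It defines $\delta_3$, which is analytic by the implicit function theorem.

If $\frac53\le m\le3$, the arc starts at $d_-<-1$ and decreases throughout, by Lemma~\ref{stieltjes}$(b)$.

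In all cases $D$ has a limit at the far end of the arc. By (O), and because $T'<0$ on $d=0$ for $0<m<3$, this limit is $\mathcal G(F)$. For $m=3$ the same conclusion follows from Lemma~\ref{stieltjes}$(c)$. Counting the points of the arc with a given value of $d$ now gives Theorem~\ref{B} in this set.

As $m\to m_3$ or $m\to\frac53$, the degenerate orbit cannot converge to a periodic orbit, since there is no degenerate one for these two values. In the first case it tends to the center, by Lemma~\ref{stieltjes}$(c)$. In the second it tends to the outer boundary, by \eqref{second}. This identifies the two ends of $\delta_3$.

\smallskip
\emph{The set $d<0$, $3<m<5$.} By Lemmas \ref{wave}$(b)$ and \ref{stieltjes}, a multiple zero of $T'$ has $-m<d<-1$ and $T'''>0$. By Lemma~\ref{trans}$(a)$ it continues analytically in $m$. As $m$ increases it cannot survive up to $m=5$, and by (O) it cannot escape through the outer boundary. It therefore reaches the center, which by \eqref{second} happens only at $a_1$, where $m=4$. There is a single branch through $a_1$, because $\Phi_d\ne0$ and $T'''>0$ there. So there is at most one multiple zero for each $m\in(3,4)$, and none for $m\ge4$.

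For fixed $m$, the number of critical periods can change only at such a zero or at $d_\pm$. It is $0$ for $d\le-m$ and for $d=0$, and it is $1$ between $d_-$ and $d_+$. If $3<m<4$, then $T''(h_1)<0$ at $d_-$, so the number is $2$ just to the left of $d_-$. Hence the multiple zero exists, which defines $\delta_1$ and $\mathcal W_1$. For $m=3$, the function $T'$ takes negative values whenever $-3<d<0$. Since $T'\ge0$ on $\delta_1$, this curve must tend to $(d,m)=(-3,3)$, that is, to $a=(-2,2)$.

\smallskip
\emph{The set $0<d<1$, $\frac12<\mu<0.53$.} Let $\delta_2$ be the set of parameters with a multiple zero. By Lemma~\ref{convex}, this zero is a nondegenerate minimum of $T'$ and is its only zero on $h\ge h_1$. In particular $\delta_2$ lies outside $\overline{\mathcal E}$. By Lemma~\ref{trans}$(b)$, the vector $(\partial_dT',\partial_\mu T')$ does not vanish, so $\delta_2$ is an analytic curve with this vector as a normal. It has no closed component, since on a closed curve the normal would point in the direction $(0,-1)$ somewhere.

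By (O) and \eqref{second}, the ends of $\delta_2$ lie at $a_2$ or on $d=1$. There is exactly one end at $a_2$, because $\Phi_d\ne0$ and $T'''>0$ there, while \eqref{second} has a simple zero.

To count the ends on $d=1$, take $B=C=1$ and $A=0$. The limit $R_0$ of the function $R$ of Lemma~\ref{convex} is convex. If $P=hZ-z^j$, then \eqref{dual} is a Beta integral, which is positive when $j>2\lambda$. For $\mu>\frac12$, the cases $j=1$ and $j=2$ give
\[
g\sim c\,h^{-1/(2\mu)}\ \text{ as }h\to0,\qquad g\sim c'h^{-1/(1+\mu)}\ \text{ as }h\to\infty,
\]
with $c,c'>0$. So $R_0\to+\infty$ at both ends.

For $\mu=\frac12$ we have $g=-J'*\Theta\le0$ on $t\le t_2$. Hence the analytic function $R_0$ takes negative values, and this persists for nearby $(A,\mu)$. For $\mu\ge0.53$ we have $R_0\ge0$, by Lemma~\ref{schaaf}. By Lemma~\ref{trans}$(b)$, $\min R_0$ has positive $\mu$-derivative wherever it vanishes. So it vanishes at exactly one value $\mu_*\in(\frac12,0.53]$.

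By convexity, as $A\to0$ all the multiple zeros converge to the one of $R_0$ at $\mu_*$. Hence they satisfy $\partial_\mu T'>0$, and for each small $A$ there is exactly one. Thus $\delta_2$ has a single end on $d=1$, at $F_*=(1-\mu_*)/2$, and it is one arc.

This arc divides the part of the strip outside $\overline{\mathcal E}$ into two regions, on each of which the number of critical periods is constant. One of them contains the parameters with $d\le\mu$ and has none. The other is $\mathcal W_2$. It has two, because $T''(h_1)<0$ on $\Gamma_C$ between $a_2$ and $(0,\frac14)$.

\smallskip
This proves Theorem~\ref{A} and the counts in Theorem~\ref{B}. These counts are not locally constant at any point of $\Gamma_C$, $\Gamma_B$ or the three arcs. The same is true on $\{0\}\times[F_*,\frac12]$, where there is no critical period although nearby parameters have one or two. They are locally constant everywhere else, which gives the stated expression for $\mathscr B$.
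\end{proof}

\end{document}
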